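# Subpolynomial Bohnenblust–Hille constants and the coefficients of bounded Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bohnenblust–Hille inequality bounds the $\ell^{2m/(m+1)}$ norm of the coefficients of an $m$-homogeneous polynomial by $D_m$ times its supremum on the polydisk, regardless of the number of variables. We prove that $D_m\le\exp(C(\log m)^{24/25})$. The same bound follows for complex multilinear forms, and for the coefficients of multipliers of the Hilbert space of Dirichlet series. The proof treats a monomial as a random message, and combines entropy estimates with the two constants theorem.

## 1. Introduction

This paper is about the size of the coefficients of a bounded Dirichlet series. Let $\varphi(x)=\sum_n a_n\sqrt2\sin(n\pi x)$. Hedenmalm, Lindqvist, and Seip [7] showed that the dilates $\varphi(nx)$ satisfy the upper Riesz basis inequality in $L^2(0,1)$ exactly when $\sum_n a_nn^{-s}$ is bounded in $\Re s>0$. Such series form the multiplier algebra $\mathcal M$ of their space $\mathcal H$, and Bohr's substitution $z_j=p_j^{-s}$ identifies $\mathcal M$ isometrically with $H^\infty(\mathbb D^\infty)$.

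Bohr's problem on the gap between the abscissæ of absolute and uniform convergence asks what boundedness implies about the numbers $|a_n|$. Bohnenblust and Hille [4] solved it by proving that every $m$-homogeneous polynomial $f(z)=\sum a_\alpha z^\alpha$ satisfies
$$\Big(\sum_\alpha|a_\alpha|^{\frac{2m}{m+1}}\Big)^{\frac{m+1}{2m}}\le D_m\sup_{z\in\mathbb D^N}|f(z)|,\tag{1-1}$$
with $D_m$ independent of $N$. We let $D_m$ denote the best constant.

The growth of $D_m$ has since become a problem in its own right. Defant, Frerick, Ortega-Cerdà, Ounaïes, and Seip [6] proved that $D_m\le C^m$, and Bayart, Pellegrino, and Seoane-Sepúlveda [3] that $D_m\le\exp(C\sqrt{m\log m})$. Recently, Pellegrino and Teixeira [12] obtained a polynomial bound, as well as $\liminf D_m\ge2$. The best upper bound we have found in the literature is $m^{1/2+o(1)}$, reported in [13]. For the special case of multilinear forms, [3] gives $O(m^{0.212})$. If the supremum norm is replaced by the larger completely bounded norm, the constant is $1$ [2].

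Our main result (Theorem 3.1 below) is that no power of $m$ is needed: *there is an absolute constant $C$ such that*
$$D_m\le\exp\big(C(\log m)^{24/25}\big).$$
We have not been able to decide whether $D_m$ is bounded, and the exponent $24/25$ is not optimized.

Let us describe the proof. The coefficients define a random monomial, and (1-1) amounts to a bound for its entropy per unit of degree. One can halve the degree by assigning random values to half of the variables. By hypercontractivity, this costs a constant factor, and $\log_2m$ halvings cost a power of $m$; compare [12]. We carry out many halvings at once and show that most of the cost can be avoided. If a variable is unlikely to occur in the monomial, its value is a very small displacement of a uniformly distributed point on the circle. The polynomial depends analytically on the size of these displacements, and is under control in a very large disk. The two constants theorem therefore lets us shrink all of them at little expense. This suffices for the very small coefficients (Section 3).

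For the other coefficients, many variables may be likely to occur, and which ones they are may depend on the monomial. In Sections 4 and 5, we recognize these variables from a sparse sample of the monomial. We then keep their values nearly unchanged from one halving to the next, so that they are paid for only once.

Several ingredients are borrowed. Coding arguments for Fourier entropy appear in [16], and the relation of that entropy to (1-1) is discussed in [1]. Successive monotone transport is used by Talagrand [15], and its interpolation by McCann [9]. Conditioning on a sparse sample is the idea behind Montanari's pinning lemma [11]. The resampling in phase (ii) of Section 5.1 is the proximal sampler of [8].

## 2. Entropy and polynomials on the polydisk

### 2.1. Notation and preliminaries on entropy

Throughout, $m$ is large, and $C$ denotes absolute constants. A polynomial is *normalized* if it is bounded by $1$ on the polydisk. For a multi-index $\alpha$, we write $|\alpha|$ for its degree, $\#\alpha$ for the number of nonzero entries, and $\alpha_U$ for its restriction to a set $U$ of variables. We call $\gamma$ a *part* of $\alpha$, and write $\gamma\subset\alpha$, if $\gamma=\alpha_U$ for some $U$. Entropy and mutual information are denoted by $H$ and $I$; see [5]. We use three standard devices.

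*Codes.* A code for $\gamma$ given $W$ is a length function with $\sum_\gamma e^{-\operatorname{len}(\gamma,W)}\le1$. Its expected length is at least $H(\gamma|W)$.

*Records.* Suppose a list $W$, the record, is produced from $\alpha$ by a random process. Choose a reference law for $W$ which does not depend on $\alpha$. Consider the conditional law of an entry, given $\alpha$ and the whole past of the process. The *cost* of the entry is the expected relative entropy of this law with respect to the reference law of the entry, given the earlier entries. By the chain rule, $I(\alpha;W)$ is at most the total cost. Entries which are independent under the reference law may be produced in an order depending on the past. If $\gamma$ is a function of $\alpha$, then $H(\gamma)\le I(\alpha;W)+H(\gamma|W)$.

*Change of measure.* The symbol $\mathbb E$ refers to a probability measure $P$, which is compared with a measure $Q$ of mass at most $1$. If $P\le e^\lambda Q$, Jensen's inequality shows that
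$$\int e^{\Xi}\,dQ\le1\quad\text{implies}\quad \mathbb E\,\Xi\le\lambda.\tag{2-1}$$
Let $0\le\xi_i\le B$ be an adapted sequence, and let $\bar\xi_i$ be its conditional means under $Q$. Since $e^{-x}\le1-x/2$ and $e^{x/2}\le1+x$ on $[0,1]$,
$$\int\exp\Big(\frac1B\sum_i\big(\tfrac12\bar\xi_i-\xi_i\big)\Big)dQ\le1,\tag{2-2}$$
and the same is true with $\xi_i$ and $\bar\xi_i$ interchanged. Hence
$$\mathbb E\sum\bar\xi_i\le2\,\mathbb E\sum\xi_i+2B\lambda,\qquad \mathbb E\sum\xi_i\le2\,\mathbb E\sum\bar\xi_i+2B\lambda.\tag{2-3}$$

### 2.2. Some inequalities

We use the polynomial bound [12, Theorem A] as an a priori estimate.

**Lemma 2.1** (Pellegrino–Teixeira). *We have $D_r\le Cr^C$ for all $r\ge1$.*

Put $K_r=2r^2D_r$. For a normalized polynomial with coefficients $a_\alpha$, and for $|\alpha|=r\ge1$, let
$$\Gamma(\alpha)=\frac{2r}{r+1}\log\frac{K_r}{|a_\alpha|},\qquad\omega(\alpha)=\frac{e^{-\Gamma(\alpha)}}{|a_\alpha|^2}.$$
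The homogeneous parts of a normalized polynomial are normalized. Thus $\Gamma$ is a code, and
$$\sum_{\alpha\ne0}\omega(\alpha)|a_\alpha|^2\le1,\qquad\Gamma(\alpha)=r\log\big(\omega(\alpha)K_r^2\big).\tag{2-4}$$

We put $\kappa(0)=0$ and $\kappa(r)=1+\log r$ for $r\ge1$, so that $\kappa(r)\le r$. In the next lemma, polynomials are regarded as functions of the angles $x_l$, where $z_l=e^{ix_l}$, and $dx$ is normalized Haar measure. Part (a) is a variant of Weissler's inequality [17].

**Lemma 2.2.** *Let $G=\sum G_\alpha z^\alpha$ have degree at most $d$, and let $0<\delta\le1$.*

(a) *We have $\|G\|_{2+2\delta}^2\le\sum_\alpha|G_\alpha|^2\prod_le^{3\delta\kappa(\alpha_l)}$.*

(b) *If $g$ has independent centered Gaussian coordinates of variance at most $\delta^4$, then*
$$\int\|G(x+g)\|^2_{L^4(g)}\,dx\le e^{C\delta d}\|G\|_2^2.$$

(c) *Let $G$ take values in a Hilbert space. There is a function $G^*$ with $\int G^*dx\le e^{C\delta d}\|G\|_2^2$ such that, for all real $x$ and $V$,*
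$$\|G(x+V)\|^2\le\exp\big(2\delta^{-4}|V|_2^2\big)\,G^*(x).$$

*Proof.* Consider first one variable. For $p\ge2$ and any probability measure,
$$\|G\|_p^2\le|\mathbb EG|^2+(p-1)\|G-\mathbb EG\|_p^2;$$
see [14]. The Hausdorff–Young and Hölder inequalities give
$$\|G-G_0\|_{2+2\delta}^2\le\sum_{r\ge1}(2r^2)^\delta|G_r|^2,$$
and (a) follows. From $\|G(x+V)-G(x)\|\le|V|\sum r\|G_r\|$ and the Cauchy–Schwarz inequality, we get
$$\|G(x+g)\|_{L^4(g)}^2\le|\mathbb E_gG(x+g)|^2+C\delta^4\sum r^4|G_r|^2,$$
$$\|G(x+V)\|^2\le(1+2\delta^{-4}V^2)\Big(\|G(x)\|^2+\delta^4\sum r^4\|G_r\|^2\Big).$$
In all three cases, the right hand side is a sum of squares of linear expressions in $G$. The inequalities may therefore be applied to one variable at a time, with Minkowski's inequality in (a) and (b). To finish (b) and (c), we integrate in $x$ and use $\log(1+C\delta^4r^4)\le C\delta r$. ∎

**Lemma 2.3** (two constants theorem). *Let $R\ge2$ and $\zeta_1\in[0,1]$, and let $\mathcal E\subset[0,1]$ be a segment of length $\delta$. There is a probability measure $\varpi$ on $\mathcal E$ such that every subharmonic $u\le0$ in $|\zeta|<R$ satisfies*
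$$u(\zeta_1)\le\Big(1-\frac{\log(4/\delta)}{\log R}\Big)\int u\,d\varpi.$$

*Proof.* Take the harmonic measure at $\zeta_1$ of the disk slit along $\mathcal E$, restrict it to $\mathcal E$, and normalize. The Green function of $\mathbb C\setminus\mathcal E$ with pole at infinity is at most $\log(4/\delta)$ at $\zeta_1$, and at least $\log R$ on the circle. The quotient of these numbers bounds the harmonic measure of the circle. ∎

### 2.3. Open and fixed variables

Let $f$ be normalized, of degree $d\le m$. Given a set $F$ of variables, we write $f=\sum_\beta f(\beta;x)z^\beta$, where $\beta$ is supported in $F$, and $x$ consists of the angles of the other variables. We call $(\beta,x)$ a *state*, in which the variables of $F$ are *open* and the others are *fixed*. The states carry the measure
$$\mu_F=|f(\beta;x)|^2\,dx.$$
Since $|f(z)|\le\max(1,|z|_\infty)^d$, we have, for complex angles,
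$$\sum_\beta|f(\beta;x)|^2\le e^{2d|\Im x|_\infty}.\tag{2-5}$$

The data of a state outside a set $B$ of variables single out a scalar polynomial $G$ in the variables of $B$. To *fix* $B$ is to discard its exponents and draw its angles with density $\rho=|G|^2/\|G\|_2^2$. To *open* $B$ is to discard its angles and draw its exponents with probabilities $|G_\beta|^2/\|G\|_2^2$. By Parseval's identity, these operations carry $\mu_F$ to $\mu_{F\setminus B}$ and back. Lemma 2.2(a) gives
$$\int\rho\log\rho\,dx\le\log\int\rho^2dx\le6\deg G.\tag{2-6}$$

We speak of a *step* when $B$ is a single variable. Under the law $|G_r|^2/\|G\|_2^2$, let $p$ be the probability that $r\ne0$, and let $\bar\kappa$ be the mean of $\kappa(r)$. Thus $p\le\bar\kappa$. With $\delta=1/\log m$, Lemma 2.2(a) gives
$$\int\rho^{1+\delta}dx\le e^{C\delta\bar\kappa},\qquad\int\rho\log\rho\,dx\le C\bar\kappa.\tag{2-7}$$
Let $b\mapsto x=b+V(b)$ be the inverse of the primitive of $\rho$ that vanishes at $0$. The function $V$ is periodic, and the map carries the uniform distribution modulo $2\pi$ to $\rho$. Since $\|\rho-1\|_1\le4\sqrt p$, we have, for $0\le\zeta\le1$,
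$$|V|\le C\sqrt p,\qquad 1+\zeta V'(b)=1-\zeta+\zeta/\rho(x)\ge\rho(x)^{-\zeta}.\tag{2-8}$$

Suppose that, starting from $\mu_F$, we fix a prescribed list of variables step by step. Given all later states, the exponent $r$ discarded in a step has the law $|G_r|^2/\|G\|_2^2$. Hence (2-2) applies to $\kappa(r)$ and $\bar\kappa$ *in reversed time*, even conditionally on the final state, with $2\log m$ as the upper bound. We may also restrict the sum to the steps in which $p$ belongs to a given set.

### 2.4. Trees. A crude estimate

Assign to each variable an independent uniformly distributed binary word of length $\ell$. For a word $u$ of length at most $\ell$, called a *node*, let $U_u$ be the set of variables whose words begin with $u$. We write $v$ for a child of $u$, and $v'$ for the other child. The $2^\ell$ leaves are denoted by $A$.

The *plain descent* starts at the root with all variables open and exponents $\alpha$. Along the edge from $u$ to $v$, it fixes $U_{v'}$. At the node $u$, we then have angles $x_u$ outside $U_u$, and a normalized polynomial $f_u=f(x_u,\cdot)$.

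**Lemma 2.4.** *Let $f$ be a random normalized polynomial, and let $\gamma\subset\alpha$ be random multi-indices. Suppose the law of $(f,\alpha)$ is at most $w(f,\alpha)|\widehat f(\alpha)|^2Q_0(df)$, where $Q_0$ is a probability measure. Then, with $t=\#\alpha+2$,*
$$H(\gamma|f)\le\mathbb E[\#\gamma\log w]+C\,\mathbb E\big[\big(|\alpha|+t\log(|\alpha|+2)\big)\log t\big].$$

*Proof.* Take $\ell=\lceil2\log_2t\rceil$. Condition the words on being distinct on the support of $\alpha$, an event of probability at least $\frac12$. Put $d_u=|\alpha_{U_u}|$. We run the plain descent through the nodes with $d_u>0$, but before leaving $u$, we replace the current polynomial by its part of degrees $d_v,d_{v'}$ in $U_v,U_{v'}$. This part is again normalized. Recording $\ell$, the words, and the degrees costs at most $C\,\mathbb E[t\ell\log(|\alpha|+2)]$. By (2-6), the angles cost at most $6\,\mathbb E[\ell|\alpha|]$.

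At a leaf, $f_A$ is homogeneous of degree $r=d_A$, and the remaining monomial is a power $z_l^r$. Let $a_A$ be its coefficient. Averaging each variable over the $r$-th roots of unity, we see that the coefficients of the pure powers in $f_A$ have $\ell^1$ norm at most $1$. So $l$ has a code of length $\log(1/|a_A|)$. For the same reason, the expectation of $1/(w|a_A|)$ over the event that $\ell$ and the degrees along the branch to $A$ take given values is at most $2$. Summing over these values, we find that
$$\Xi=\sum_{A:\,d_A>0}\frac{8^{-\ell}(|\alpha|+1)^{-2\ell-2}}{w|a_A|}$$
has $\mathbb E\,\Xi\le C$. Moreover,
$$\log(1/|a_A|)\le\log w+C\ell\log(|\alpha|+2)+\Xi/t.$$
We encode $\gamma$ by telling which of these leaves it meets, at length $t$, and then naming its variables. ∎

## 3. The theorem on coefficients

**Theorem 3.1.** *There is an absolute constant $C$ such that $D_m\le\exp(C(\log m)^{24/25})$ for all $m$.*

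A complex $m$-linear form is an $m$-homogeneous polynomial with the same supremum norm, so the theorem covers that case too. Let $\Omega(n)$ be the number of prime factors of $n$, counted with multiplicity.

**Corollary 3.2.** *If $f(s)=\sum a_nn^{-s}$ belongs to $\mathcal M$, then*
$$\Big(\sum_{\Omega(n)=m}|a_n|^{\frac{2m}{m+1}}\Big)^{\frac{m+1}{2m}}\le\exp\big(C(\log m)^{24/25}\big)\|f\|_{\mathcal M}.$$

*Proof.* By [7, Section 3], the associated power series has norm $\|f\|_{\mathcal M}$ in $H^\infty(\mathbb D^\infty)$. Apply the theorem to the $m$-homogeneous part of its restriction to $N$ variables, and let $N\to\infty$. ∎

The proof of Theorem 3.1 has two parts. Let $f=\sum a_\alpha z^\alpha$ be normalized and $m$-homogeneous. For $a_\alpha\ne0$, put $n(\alpha)=|a_\alpha|^{-2/(m+1)}$, so that
$$|a_\alpha|^{\frac{2m}{m+1}}=n(\alpha)|a_\alpha|^2=n(\alpha)^{-m}.$$
Let $\varepsilon$ be the power of $2$ with $(\log m)^{-1/25}\le\varepsilon<2(\log m)^{-1/25}$.

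**Proposition 3.3.** *The sum of $n(\alpha)|a_\alpha|^2$ over $\log n(\alpha)\ge\log^{10}m$ is at most $(\log m)^C$.*

**Proposition 3.4.** *If $\varepsilon\log m\le\log n\le\log^{10}m$, then $n\sum_{n(\alpha)\ge n}|a_\alpha|^2\le m^{C\varepsilon}$.*

The terms with $n(\alpha)<m^\varepsilon$ contribute at most $m^\varepsilon$, by Parseval's identity. The middle range is covered by $\log^{10}m$ classes of the form $n\le n(\alpha)<en$. Thus the two propositions imply the theorem. We prove the first one now, and the second in Sections 4 and 5.

### 3.1. The very small coefficients: the setting

Given a set of multi-indices with $\log n(\alpha)\ge\log^{10}m$, let $Z$ be the sum of $n(\alpha)|a_\alpha|^2$ over it, and suppose that $Z\ge1$. Draw $\alpha$ from the set with probability $w|a_\alpha|^2$, where $w=n/Z$ and $n=n(\alpha)$. Then
$$H(\alpha)\ge m\,\mathbb E\log n.\tag{3-1}$$
If the set consists of the multi-indices with $\#\alpha\le m-m/\log m$, this contradicts Lemma 2.4. These therefore contribute less than $1$, and we take the set of all the others.

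Choose a tree with $L$ leaves, where $k=m/L$ lies between $\log^5m$ and $2\log^5m$. Write $\alpha_A=\alpha_{U_A}$. Given $\alpha$, we condition the words on the event that $k/2\le\#\alpha_A\le2k$ for all $A$. It has probability at least $\frac12$, by Chernoff's inequality. The leaves with $|\alpha_A|>4k$ then have total degree at most $2m/\log m$.

Run the plain descent step by step, in decreasing order of the variables on each edge. Each new angle is produced as $b+V(b)$ from a fresh uniform $b$. Let $Q$ describe the same process, started from the weights $|a_\alpha|^2$ with unconditioned words. Then $P\le2wQ$. Define $i=i(\alpha)$ by $2^i\le\log n<2^{i+1}$. A step is *heavy* if $p>\exp(-2^{i-1})$, and *light* otherwise.

Let $\Gamma_A$ and $\omega_A$ be the quantities in (2-4) for $f_A$ and $\alpha_A$. The functions
$$\psi_i(\omega)=\tfrac18\big(i^{-2}+1_{[2^{i-1},2^{i+2}]}(\log(Z\omega))\big)$$
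satisfy $\sum_i\psi_i\le1$. Put
$$\eta_A=\log\frac{2w}{\omega_A\psi_{i}(\omega_A)},\qquad\eta=\frac1L\sum_A\mathbb E\,\eta_A^+.$$
By (2-4), $\mathbb Ee^{-\eta_A}\le1$. Hence $\mathbb E\,\eta_A^-\le1$ and $\mathbb E\max_A\eta_A^-\le\log(L+1)$, which gives $\mathbb E\sum|\alpha_A|\eta_A^-\le Cm$. If the indicator in $\psi_i(\omega_A)$ vanishes, then $|\eta_A|\ge2^{i-1}$. So in any case $-\log\psi_i(\omega_A)\le\log8+|\eta_A|/2$, that is,
$$\log\omega_A\le\log(16w)-\tfrac12\eta_A^++\tfrac32\eta_A^-.$$
Since $\sum|\alpha_A|\log|\alpha_A|\le Cm\log\log m$, we obtain from (2-4) that
$$\mathbb E\sum_A\Gamma_A\le m\big(\mathbb E\log n-\log Z-\eta/4+C\log\log m\big),\qquad\mathbb E\sum_A2^{-i}\Gamma_A\le Cm.\tag{3-2}$$

### 3.2. Heavy steps are rare

Fix an edge and a leaf $A$ below it. For each value of $i$, let $\Xi_i$ be the exponent in (2-2), formed in reversed time from all steps on the edge, or from the heavy ones. Then
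$$\mathbb E\exp(\Xi_{i(\alpha)}-\eta_A)\le\int\sum_i\omega_A\psi_i(\omega_A)e^{\Xi_i}dQ\le1.$$
We apply Jensen's inequality, average over $A$, and sum over the edges. This gives
$$\mathbb E\sum\bar\kappa\le2\,\mathbb E\sum\kappa(r)+Cm\eta/\log^4m,\tag{3-3}$$
both for the sum over all steps and for the sum over the heavy steps. The former is therefore at most $Cm(\log m+\eta)$. By (2-7), so is the cost of recording all the angles.

Consider the edges from $u$ to $v=u0$ on one level of the tree; the edges to $u1$ are treated in the same way. Let $\beta$ arise from $\alpha$ by deleting the variables fixed in heavy steps on these edges, and put $h=\#\alpha-\#\beta$. Given $\beta$, the words, and the angles, we know $\alpha$ on each $U_v$. We encode $\alpha$ on each $U_{v'}$ in increasing order. On reaching a variable, we know the number $p$ of its step. If the variable does not occur in $\beta$, we assign probability $p/(2r^2)$ to each exponent $r\ge1$, and the rest to $0$. The length of this code is at most $\frac12h\log n+Cm+2\sum p$.

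Applying Lemma 2.4 to $\beta$, we get
$$H(\alpha)\le\mathbb E[(m-h/2)\log n]+Cm(\log^2m+\eta).$$
By (3-1), $\mathbb Eh\le Cm(1+\eta)/\log^8m$. We sum over the levels, and use $\kappa\le2\log m$ and (3-3), to arrive at
$$\mathbb E\sum_{\text{heavy}}\bar\kappa\le Cm(1+\eta)/\log^4m.\tag{3-4}$$

### 3.3. Proof of Proposition 3.3

Replace the angle $b+V(b)$ of each light step by $b+\zeta V(b)$, without changing the process itself. Let $a_A(\zeta)$ be the resulting coefficient of $z^{\alpha_A}$ at the leaf $A$, and $\Gamma_A(\zeta)$ the resulting code length for real $\zeta$. By (2-5) and (2-8), $|a_A(\zeta)|\le e$ in the disk of radius $R=\exp(2^i/5)$.

Given $\alpha$, draw $\zeta$ independently of the process, from the measure of Lemma 2.3 with $\zeta_1=1$ and $\mathcal E=[0,\log^{-2}m]$. The lemma, applied to $\log|a_A|-1$, and the second estimate in (3-2) give
$$\mathbb E\sum\Gamma_A(\zeta)\le\mathbb E\sum\Gamma_A+Cm\log\log m.$$
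Record the words and the modified angles, with uniform reference law. By (2-7) and (2-8), a light step costs at most $C\zeta\bar\kappa$, and a heavy one at most $C\bar\kappa$. By (3-3) and (3-4), the total cost is at most $m(1+\eta/4)$. Given this record, $\sum\Gamma_A(\zeta)$ is a code for $\alpha$. So (3-2) yields
$$H(\alpha)\le m(\mathbb E\log n-\log Z+C\log\log m).$$
Comparing with (3-1), we conclude that $\log Z\le C\log\log m$. ∎

## 4. Ensembles of polynomials

We turn to Proposition 3.4. Write $\sum_{n(\alpha)\ge n}|a_\alpha|^2=e^{-\lambda}$. We may assume that $\lambda\le\log n$. Put
$$\Delta=\tfrac16\log n,\qquad\ell=\varepsilon^{-8},\qquad L=2^\ell,\qquad\tau=\varepsilon^{10}=2^{-j}.$$
Then
$$\Delta\ge\varepsilon^{-24}/6,\qquad\lambda+\log m\le C\Delta/\varepsilon.\tag{4-1}$$
The number $L$ exceeds every fixed power of $\log m$, and $L=m^{o(1)}$. We write $\le_*$ for an inequality which holds up to an additive error $L^2(\log m)^C$. At most $CL$ such errors will be added, so that their sum is $O(L^4)$.

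### 4.1. Ensembles and their excess

An *ensemble of size $k$* is a random triple $(\Phi,c,\alpha)$ of the following kind. The polynomial $\Phi(y,z)=\sum_cy^c\Phi_c(z)$ is normalized. Each $\Phi_c$ is homogeneous of degree at most $m$, and at most $M=(m+1)^{L\log_2(m/k)}$ of them are nonzero. For some probability measure $Q_0$, the law $P$ of the triple and the measure $Q=Q_0(d\Phi)|\widehat\Phi_c(\alpha)|^2$ satisfy
$$P\le e^\lambda Q,\qquad\mathbb E|\alpha|=k,\qquad\int(1+t)^{\#\alpha}dQ\le e^{tk}\quad(t\ge0).\tag{4-2}$$
Our given polynomial defines an ensemble of size $m$, with no variables $y$, if $\alpha$ is drawn from the set $n(\alpha)\ge n$ with probability $e^\lambda|a_\alpha|^2$.

Note that $\lambda+\log M\le L^2$. Suppose the law of a pair $(W,\gamma)$ is at most $e^{\lambda-\phi(W,\gamma)}Q_1(dW)$, where $Q_1$ has mass at most $M$. Then Jensen's inequality gives
$$\mathbb E\,\phi\le H(\gamma|W)+\lambda+\log M\le_*H(\gamma|W).\tag{4-3}$$

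From now on, $f=\Phi_c$ and $d=|\alpha|$. Put
$$h(\gamma)=-\log\sum_{\beta\supset\gamma}|\widehat f(\beta)|^2.$$
A multi-index of degree $d$ has at most $2^d$ parts, so $h(\gamma)+d$ is a code. We *tag* each variable $z_l$ independently with probability $\tau$, and let $T$ be the set of tagged variables. Write $\#'\gamma$ for the number of untagged variables in $\gamma$, and define
$$X_T(\alpha)=\max_{\gamma\subset\alpha}\big(h(\gamma)-3\Delta\,\#'\gamma\big),\qquad X=\frac{\mathbb EX_T(\alpha)}k,\qquad Y=\frac{\mathbb Eh(\alpha)}k.$$
We call $X$ the *excess* of the ensemble. Since $h$ is increasing, $X\le Y\le X+3\Delta$, and the maximum is attained at some $\gamma\supset\alpha_T$. For the initial ensemble, the choice $\gamma=\alpha$ shows that
$$X\ge3\Delta+3\tau\Delta.\tag{4-4}$$

**Lemma 4.1.** *If $k\ge L^9$, then $Y\le C\Delta/\varepsilon$. If also $k\le L^{10}$, then*
$$X\le(\lambda-3\Delta)^++3\tau\Delta+C\ell^2.$$

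*Proof.* Fix the variables $y$ of $\Phi$. By the Cauchy–Schwarz inequality, the density used is at most $M$, so the angles cost at most $\log M$. We obtain a normalized polynomial in $z$, to which (2-4) and Lemma 2.4 apply with $w=e^\lambda$.

For $\alpha\ne0$, we have $\log\omega\le\lambda+\log m+e^{-\lambda}\omega/m$. Hence (2-4) and (4-3) give $kY\le_*Ck(\lambda+\log m)$, which proves the first assertion.

By (4-2) with $t=1$, the probability that $\#\alpha>2k$ is less than $m^{-2}$. For a maximizing $\gamma$, Lemma 2.4 and (4-3) therefore give
$$\mathbb Eh(\gamma)\le_*\lambda\,\mathbb E\#\gamma+Ck\log^2k.$$
Since $\#'\gamma\ge\#\gamma-\#\alpha_T$, the second assertion follows. ∎

### 4.2. Subdivision

Choose words of length $i$, where $1\le i\le\ell$. For each leaf $A$, multiply the variables of $U_A$ in $\Phi$ by a new variable $y_A$. The effect is that $f$ is replaced by its part which has the same degree as $\alpha$ in every $U_A$. This does not decrease $h$, and it leaves $h(\alpha)$ unchanged. We keep the notation $f$, and let $d_u$ be its degree in $U_u$.

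Now run any process on the tree which, along the branch to each leaf $A$, carries the weights $|\widehat f(\alpha)|^2$ to $\mu_{U_A}$. Choose $A$ uniformly, and substitute the angles $x_A$ in $\Phi$. Together with the exponents at $A$, this is an ensemble of size $2^{-i}k$. Indeed, the new $Q_0$ corresponds to uniform angles, and under the new $Q$, the multi-index is distributed as $\alpha_{U_A}$. We call this a *subdivision of depth $i$*, and denote its parameters by $X'$ and $Y'$. We write $h_A$ for the function $h$ of $f_A$.

The process may use the tags, provided that it has the stated property for every $T$. The tags need then not be independent of the new ensemble. Nevertheless, for any parts $\gamma_A$ of the multi-indices at the leaves,
$$\mathbb E\sum_A\big(h_A(\gamma_A)-3\Delta\,\#'\gamma_A\big)\le kX'+2k\qquad(k\ge L^{10}).\tag{4-5}$$
To see this, note that the tags are independent of the new ensemble under $Q$. The function $X_T$ at a leaf depends on at most $d_A$ tags, each of which changes it by at most $3\Delta$. Let $\bar X$ be its mean over independent tags. McDiarmid's inequality [10] bounds the mean of $e^{t(X_T-\bar X)}$ by $\exp(9t^2\Delta^2d_A/8)$. With $t=1/(2\Delta^2)$, we get from (2-1) that $\mathbb E(X_T-\bar X)\le_*\mathbb Ed_A$, and (4-5) follows.

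Put $J=H(\alpha_T|\Phi,c,T)$. We say that the ensemble is *regular* if
$$J\le\tau k(Y+\varepsilon^6\Delta).\tag{4-6}$$

**Lemma 4.2.** *Let $k\ge L^{10}$. Then $J\le C\varepsilon^9\Delta k$. If the ensemble is not regular, the plain descent of depth $j$ gives $X'\ge X-Cj$ and $Y'\ge Y+\varepsilon^6\Delta/2$.*

*Proof.* Condition on $\Phi$, $c$, the words, the degrees, and the tags. By (2-6), the angles of the plain descent cost at most $6jk$. Given the angles, encode a maximizing $\gamma$ leaf by leaf, with the codes $h_A+d_A$. By (4-3) and (4-5), $X\le X'+Cj$.

The angles on one branch cost at most $6k$, and $U_A$ is distributed as $T$. Since the degrees have entropy at most $L^2$, it follows that $J\le_*\tau kY'+Ck$. The remaining assertions follow from this, Lemma 4.1, and (4-1). ∎

The next section is devoted to the regular case.

**Theorem 4.3.** *A regular ensemble of size $k\ge L^{10}$ has a subdivision of depth $\ell$ with $X'\ge X-C\varepsilon\ell$.*

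### 4.3. Proof of Proposition 3.4

Starting with the initial ensemble, we apply Lemma 4.2 or Theorem 4.3 until the size is between $L^9$ and $L^{10}$. Consider
$$\Psi=(1-\delta)X+\delta Y,\qquad\delta=C_1j/(\varepsilon^6\Delta).$$
If $C_1$ is a large enough constant, Lemma 4.2 does not decrease $\Psi$. Since $0\le\Psi-X\le3\delta\Delta\le C\varepsilon\ell$, Theorem 4.3 decreases it by at most $C\varepsilon\ell$. The latter is used at most $\ell^{-1}\log_2m$ times. Thus the excess falls by at most $C\varepsilon\log m$ altogether. As $\ell^2\le\varepsilon\log m$, we get from (4-4) and Lemma 4.1 that
$$3\Delta\le(\lambda-3\Delta)^++C\varepsilon\log m.$$
Hence $\log n=6\Delta\le\lambda+C\varepsilon\log m$. ∎

## 5. The subdivision of a regular ensemble

Choose words of length $\ell$ and tags, and replace $f$ as in Section 4.2. Choose also independent thresholds $\vartheta_l$, uniformly distributed on $[\Delta,2\Delta]$. All entropies, codes, and records in this section are conditional on $\Phi$, $c$, the words, the degrees, the tags, and the thresholds.

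### 5.1. The process

Each node $u$ will receive angles $x_u$ outside $U_u$. We associate with $u$ the *station* $u$, which has the angles $x_u$ and the set $U=U_u$. For each child $v$, we also have the station $v^-$, which has the angles $x_u$ and the set $U=U_v$. At a station, we write $t=\alpha_{T\cap U}$.

Each station makes predictions as follows. Draw $\beta$ with probability proportional to $|f(\beta;x_u)|^2$. For $l\in U$, let $\pi_l$ be the conditional law of $\beta_l$, given that $\beta_i=\alpha_i$ for all $i<l$ in $T\cap U$. Put
$$q_l=1-\pi_l(0),\qquad S=\{l\in U\setminus T:\ q_l>e^{-\vartheta_l}\}.$$
We denote these sets by $S_u$ and $S_{v^-}$.

At the node $u$, the open variables will be those of $U_u\setminus S_u$. We start with all variables open and make move 0. Along each edge from $u$ to $v$, we then make moves 1, 2, and 3.

- *Move 0* acts on all variables, and fixes the set $S$ of the root.
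- *Move 1* acts on $U_v$, and changes its fixed subset from $S_u\cap U_v$ to $S_{v^-}$.
- *Move 2* acts on $U_{v'}$, and fixes all its open variables: first the untagged ones, in decreasing order, and then the tagged ones. The resulting angles on $U_{v'}$, together with $x_u$, form $x_v$.
- *Move 3* acts on $U_v$, and changes its fixed subset from $S_{v^-}$ to $S_v$.

Finally, at each leaf $A$, we open $S_A$. Note that the tagged variables of $U_u$ are open at $u$, and have their original exponents.

To carry out the moves, we give every variable a real *marker*. The initial markers are independent and uniform on $[0,2\pi)$. The marker of a fixed variable is its angle. Below, $g$ is always a fresh centered Gaussian variable of variance $\varepsilon^4$. A move changes each marker in the set on which it acts exactly once, in three phases.

(i) The variables to be opened are opened step by step. The marker $x=b+V(b)$ is replaced by $b+g$.

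(ii) Let $\rho$ be the joint conditional density of those variables in the set that remain fixed, as in Section 2.3. Add independent Gaussians of variance $\varepsilon^4/2$ to their markers, and call the result $\xi$. Let $\mathcal N_\xi$ be the Gaussian measure with this variance, centered at $\xi$. Draw the new markers from the normalization of $\rho\,d\mathcal N_\xi$.

(iii) The variables to be fixed are fixed step by step. If $b$ is the marker plus $g$, the new marker is $b+V(b)$.

For a variable in the set which remains open, we just add $g$ to the marker.

We extend $P$ and $Q$ by running this process, so that still $P\le e^\lambda Q$. Under $Q$, the following holds at every moment along a branch. *On the event that the open set is $F$, the state has the law $\mu_F$, restricted to the states for which the rules prescribe $F$. The markers of the open variables are uniform modulo $2\pi$, and independent of each other and of the state.*

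Indeed, the open sets before and after an operation are determined by data which the operation leaves unchanged. These are $x_u$ and $\alpha_{T\cap U_u}$ in move 1 and in the untagged portion of move 2. They are $x_u$ and $\alpha_{T\cap U_v}$ in the tagged portion, and $x_v$ and $\alpha_{T\cap U_v}$ in move 3. In move 0, they are $\alpha_T$. Conditionally on these data, Section 2.3 applies to phases (i) and (iii), and phase (ii) preserves $\rho$ by Bayes' formula.

In particular, we have a subdivision. We may also *complete* a state, for the purpose of an estimate, by opening all fixed variables of $U_u$ (of $U_v$, after move 2). Under $Q$, the completed state has the law $\mu_{U_u}$ (or $\mu_{U_v}$), independently of the tags and the thresholds. We write $\tilde\alpha$ for its multi-index.

A step is *light* if it belongs to a move 2, its variable is untagged, and $p\le e^{-\Delta/4}$. All other steps in the moves are *heavy*. We let $r$ be the exponent created or discarded in a step. In each move on an edge from $u$, these exponents sum to at most $d_u$.

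### 5.2. Four elementary estimates

We apply (2-3), forward for openings and in reversed time for fixings. For the light steps of a move, and likewise for its heavy steps, this gives
$$\mathbb E\sum p\le\mathbb E\sum\bar\kappa\le_*2\,\mathbb E\sum\kappa(r).\tag{5-1}$$

At each station, the product of the $\pi_l(\alpha_l)$ over $T\cap U$ is the conditional $Q$-probability of $t$. Hence, by (4-3),
$$H(t|x_u)\le-\mathbb E\sum_{l\in T\cap U}\log\pi_l(\alpha_l)\le_*H(t|x_u).\tag{5-2}$$

Next, if $\beta$ is any part of the open exponents in $U_v$ after move 2, then
$$I(\beta;x_v|x_u)\le_*7\,\mathbb Ed_u.\tag{5-3}$$
To see this, complete the state. Given $\tilde\alpha$ and $x_u$, let the new angles have density $\rho$ under $Q$, and $\rho_P$ under $P$. The chain rule gives $\mathbb E\log(\rho_P/\rho)\le\lambda$. By (2-1) and (2-6), $\mathbb E\log\rho\le6\,\mathbb Ed_u+\lambda$. It remains to note that $H(\beta|\tilde\alpha)\le\mathbb Ed_u$.

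Finally, at a station, let $\nu$ be the probability measure on multi-indices $e$ supported in $U$ that is proportional to $\prod_{e_l\ne0}\varepsilon q_l/e_l^2$. Its normalizing sum is at most $\exp(2\varepsilon\sum q_l)$. Reveal the tags and the tagged exponents in $U$ in increasing order. Under $Q$, the event that $l\in T$ and $\alpha_l\ne0$ has conditional probability $\tau q_l$. So (2-3) gives $\mathbb E\sum q_l\le_*2\,\mathbb Ed_u$. Since $\log e_l\le\log(1/\varepsilon)+\varepsilon e_l$, any random $e$ supported in $S$ with $|e|\le d_u$ satisfies
$$-\mathbb E\log\nu(e)\le_*\tfrac52\Delta\,\mathbb E\#e+C\varepsilon\,\mathbb Ed_u.\tag{5-4}$$

### 5.3. The fixed sets change little

Let $\gamma\supset\alpha_T$ attain the maximum in $X_T(\alpha)$. We follow each variable of $\gamma$ along the branch given by its own word. It is *lost* in the first move of type 0, 1, or 3 that fixes it. Each such move leads to a station $\sigma$, and we let $e_\sigma$ be the part of $\gamma$ lost in it. Let $\gamma_\sigma$ be the part of $\gamma$ in the set $U$ of $\sigma$ that has not been lost so far. Then $\gamma$ is the disjoint union of the $e_\sigma$ and the $\gamma_A$. By (4-3) and (4-5),
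$$k(X-X')\le H(\gamma)-\mathbb E\sum_Ah_A(\gamma_A)-3\Delta\,\mathbb E\sum_\sigma\#e_\sigma+Ck.\tag{5-5}$$

Put
$$I_u=I(\alpha_{T\cap U_{u0}};\alpha_{T\cap U_{u1}}|x_u),\qquad\mathcal I=\sum_uI_u.$$
Tagged variables are never lost, so $\gamma_\sigma$ determines the $t$ of its station. Therefore, using (5-3) in the second line,
$$H(\gamma_u|x_u)\le\sum_v\big(H(\gamma_{v^-}|x_u)+H(e_{v^-}|t,x_u)\big)-I_u,$$
$$H(\gamma_{v^-}|x_u)\le_*H(\gamma_v|x_v)+H(e_v|t,x_v)+7\,\mathbb Ed_u.$$
We sum over the tree, and estimate the entropy of each $e_\sigma$ by (5-4). Inserting the result in (5-5), we find that $k(X-X')\le C\ell k-\mathcal I$. So there is nothing more to prove unless
$$\mathcal I\le C\ell k,\tag{5-6}$$
which we now assume. For the stations of either kind on one level, we then have, by Lemma 4.2,
$$\sum H(t|x_u)\le J+\mathcal I\le C\varepsilon^9\Delta k.\tag{5-7}$$

**Lemma 5.1.** *The expected number of steps with $r\ne0$, in all moves of types 1 and 3 together, is at most $C\varepsilon^6k$.*

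*Proof.* Consider one such move, and complete the state after phase (i). Let $\pi_l,q_l$ belong to the station $v^-$. Let $\pi_l',q_l'$ belong to the station $u$ for move 1, and to $v$ for move 3. A variable $l\in U_v$ is counted only if $\tilde\alpha_l\ne0$ and $e^{-\vartheta_l}$ lies between $q_l$ and $q_l'$. Under $Q$, given the completed state and the tags, these events are independent, with probabilities at most
$$\xi_l=1_{\{\tilde\alpha_l\ne0\}}\min\big(1,|\log(q_l'/q_l)|/\Delta\big).$$
Given the completed state, $\xi_l$ depends only on the tags of the variables $i<l$. By two applications of (2-3), the expected count is $\le_*4\tau^{-1}\,\mathbb E\sum_{l\in T\cap U_v}\xi_l$.

Now condition on the tags and the angles of the primed station, and reveal its tagged exponents in increasing order. Under $Q$, the conditional law of $\alpha_l$ is $\pi_l'$. Put
$$\Xi_l=1_{\{\alpha_l\ne0\}}\big(|\log(q_l'/q_l)|-\log4\big)-\log\frac{\pi_l'(\alpha_l)}{\pi_l(\alpha_l)}.$$
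By the Cauchy–Schwarz inequality, the conditional mean of $e^{\Xi_l/2}$ is at most
$$\sqrt{(1-q_l)(1-q_l')}+\tfrac12\max(q_l,q_l')\le1.$$
So (2-1) gives, with sums over $T\cap U_v$,
$$\Delta\,\mathbb E\sum\xi_l\le_*\mathbb E\sum\log\frac{\pi_l'(\alpha_l)}{\pi_l(\alpha_l)}+2\,\mathbb Ed_u.$$
By (5-2), the first term on the right, summed over the two moves 1 from $u$, is $\le_*I_u$. For a move 3, it is $\le_*7\,\mathbb Ed_u$, by (5-2) and (5-3). The total count is thus at most $C(\mathcal I+\ell k)/(\tau\Delta)$. We conclude by (5-6) and (4-1). ∎

### 5.4. The cost of the markers

For $0\le\zeta\le1$, let $W_\zeta$ be the record of the initial markers and of all new markers produced in the moves, except that in a light step we record $b+\zeta V(b)$. No later move acts on the marker of a light step. Under the reference law, the initial markers are uniform, and all increments are independent centered Gaussians of variance $\varepsilon^4$.

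**Lemma 5.2.** *The cost of $W_\zeta$ is at most*
$$C\varepsilon\ell k+C\varepsilon^{-4}\Big(\zeta\ell k+\mathbb E\sum_{\text{heavy}}\kappa(r)\Big).$$

*Proof.* A variable which remains open costs nothing. In phase (i), the increment is $g-V(b)$, and it costs $\mathbb EV^2/(2\varepsilon^4)\le C\varepsilon^{-4}\mathbb Ep$.

In phase (ii), let $\Theta$ be the quotient of the norms of $\rho$ in $L^2(\mathcal N_\xi)$ and $L^1(\mathcal N_\xi)$. Comparing with two Gaussian half steps, we see that the cost is at most $2\,\mathbb E\log\Theta$. Under $Q$, the point $\xi$ has the density $\|\rho\|_{L^1(\mathcal N_\xi)}$ modulo $2\pi$. By Lemma 2.2(b), the conditional mean of $\Theta$ is then at most $e^{C\varepsilon d_u}$. So (2-1) shows that the cost is $\le_*C\varepsilon\,\mathbb Ed_u$.

In phase (iii), the recorded increment is $g+\zeta'V(b)$, where $\zeta'=\zeta$ for a light step and $\zeta'=1$ for a heavy one. By (2-8), the logarithm of its density with respect to the reference law is at most
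$$\zeta'\big(\varepsilon^{-4}gV(b)+C\varepsilon^{-4}p+\log\rho(x)\big),\qquad x=b+V(b).$$
Under $Q$, given the state and the earlier steps of the phase, $b$ is uniform modulo $2\pi$ and independent of $g$. Thus $\exp(\varepsilon^{-4}gV(b))$ has conditional mean at most $\exp(C\varepsilon^{-4}p)$. By (2-7), $\rho(x)^\delta$ has conditional mean at most $e^{C\delta\bar\kappa}$, for $\delta=1/\log m$. We apply (2-1) to each of the two resulting supermartingales, for the light and the heavy steps separately. Hence the phase costs $\le_*C\varepsilon^{-4}\,\mathbb E\sum\zeta'\bar\kappa$.

The lemma follows from (5-1), since the light steps have $\sum\kappa(r)\le\ell d$. ∎

The next lemma is where regularity is used.

**Lemma 5.3.** *On each level, the expected number of heavy steps with $r\ne0$ in the moves of type 2 is at most $C\varepsilon^6k$.*

*Proof.* Tagged variables contribute at most $\tau k$. Exponents created by an earlier opening are covered by Lemma 5.1. It remains to count the untagged variables that have been open from the start. They have $r=\alpha_l$, and $q_l\le e^{-\Delta}$, where $\pi_l$ and $q_l$ now refer to the root. By symmetry, it suffices to consider the edges with $v=u0$. Let $\mathcal K$ be the count for these edges.

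Let the record $W$ consist of $\alpha_T$, of $W_1$, and of the exponents created in moves 1 and 3. The exponents created in a move are supported in the set $S$ of the preceding station. We record them after the move, with the measure $\nu$ of that station as reference law; it is determined by the earlier entries. By Lemmas 4.2, 5.1, 5.2 and (5-4),
$$I(\alpha;W)\le J+C\varepsilon^{-4}\ell k+C\varepsilon^6\Delta k\le C\varepsilon^6\Delta k.$$
Under $P$, the tag of $l$ is independent of $\alpha$ and $\pi_l$. So (5-2), (4-6), and (4-3) give
$$-\mathbb E\sum_l\log\pi_l(\alpha_l)\le_*J/\tau\le_*H(\alpha)+\varepsilon^6\Delta k.$$

Given $W$, we encode $\alpha$ first on all the sets $U_v$, and then on each $U_{v'}$ in increasing order. When we reach an untagged $l\in U_{v'}$ that has been open from the start, we know all the other data of the state in which $l$ is fixed. Thus we know $p$. If $p>e^{-\Delta/4}$, we multiply $\pi_l(r)$ by $e^{\Delta/2}$ for $r\ge1$ and normalize. The normalizing sum is at most $1+e^{-\Delta/2}\le e^p$. For all other variables, we use $\pi_l$ itself. By (5-1), this code shows that
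$$H(\alpha|W)\le H(\alpha)+\varepsilon^6\Delta k-\tfrac12\Delta\,\mathbb E\mathcal K+Ck.$$
Since $H(\alpha)=H(\alpha|W)+I(\alpha;W)$, we get $\mathbb E\mathcal K\le C\varepsilon^6k$. ∎

Move 0 contributes at most $k$ to the sum in Lemma 5.2. For the other moves, we use Lemmas 5.1 and 5.3 together with $\kappa(r)\le1+6\log(1/\varepsilon)+\varepsilon^6r$. It follows that $\mathbb E\sum_{\text{heavy}}\kappa(r)\le C\varepsilon^5\ell k$, and hence
$$I(\alpha;W_\zeta)\le C\varepsilon\ell k\qquad(0\le\zeta\le\varepsilon^5).\tag{5-8}$$

### 5.5. Analytic continuation

Let $V_u$ be the vector of the displacements $V(b)$ in the light steps on the branch to $u$. The record $W_\zeta$ contains the points $x_u(\zeta)=x_u+(\zeta-1)V_u$. By (2-8) and (5-1),
$$|V_u|_\infty\le Ce^{-\Delta/8},\qquad\mathbb E|V_u|_2^2\le Ck.$$
For a set $\mathcal B$ of multi-indices supported in $U_u$, put
$$\phi_{\mathcal B}(\zeta)=-\log\sum_{\beta\in\mathcal B}|f(\beta;x_u(\zeta))|^2.$$
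This is nonnegative for real $\zeta$. By (2-5), the function $-\phi_{\mathcal B}-d/L^2$ is subharmonic and nonpositive in the disk of radius $R=e^{\Delta/10}$.

Draw $\zeta$, independently of everything else, from the measure of Lemma 2.3 with $\zeta_1=1$ and $\mathcal E=[0,\varepsilon^5]$. For any $\mathcal B$ determined by the process, we get
$$\mathbb E\phi_{\mathcal B}(\zeta)\le\Big(1+\frac{C\log(1/\varepsilon)}\Delta\Big)\mathbb E\phi_{\mathcal B}(1)+\frac k{L^2}.\tag{5-9}$$

We also need an estimate in the opposite direction. At a station, write $\phi_t$ for the function that belongs to $\mathcal B=\{\beta:\beta_{T\cap U}=t\}$. By (4-3), $\mathbb E\phi_t(1)\le_*H(t|x_u)$.

**Lemma 5.4.** *At every station,*
$$(1-C\ell/\Delta)\,\mathbb E\phi_t(1)\le_*\mathbb E\phi_t(\zeta)+Ck/L^2.$$

*Proof.* Apply Lemma 2.2(c), with $\delta=L^{-2}$, to $G(x)=(f(\beta;x))_{\beta\in\mathcal B}$. Put $\Xi=\log(G^*(x_u)/\|G(x_u)\|^2)$, which is nonnegative. Under $Q$, the pair $(t,x_u)$ has the density $\|G(x_u)\|^2$. Hence $\mathbb E\,\Xi\le Ck/L^2+\lambda$, by (2-1). On the segment $[1-L^{-5},1]$, we have
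$$\phi_t\ge\phi_t(1)-\Xi-2|V_u|_2^2/L^2.$$
Now use Lemma 2.3 with this segment and $\zeta_1=\zeta$, and take expectations. ∎

### 5.6. Proof of Theorem 4.3

We encode $\gamma$, given $\zeta$ and $W_\zeta$. First we encode each $\gamma_A$ at length $\phi_{\mathcal B}(\zeta)+d_A$, where $\mathcal B=\{\beta:\beta\supset\gamma_A\}$. Here $\phi_{\mathcal B}(1)=h_A(\gamma_A)$, and by Lemma 4.1,
$$\mathbb E\sum_Ah_A(\gamma_A)\le kY'\le Ck\Delta/\varepsilon.$$
By (5-9), the expected total length is at most $\mathbb E\sum h_A(\gamma_A)+C\varepsilon\ell k$.

The $\gamma_A$ determine $\alpha_T$, and hence $t$ at every station. It remains to encode the lost parts $e=e_\sigma$. Let $\phi_{t,e}$ belong to the set of $\beta\supset e$ with $\beta_{T\cap U}=t$. Since $\sum_{e\subset\beta}\varepsilon^{\#e}\le\exp(\varepsilon d_u)$, the expression
$$\phi_{t,e}(\zeta)-\phi_t(\zeta)+\#e\log(1/\varepsilon)+\varepsilon d_u\tag{5-10}$$
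is a code for $e$.

Complete the state after phase (i) of the move in which $e$ is lost. Then $e\subset\tilde\alpha$. For any given $e$, the conditional $Q$-probability of this inclusion, given $t$ and $x_u$, is $\exp(\phi_t(1)-\phi_{t,e}(1))$. Consequently,
$$\int\sum_{e\subset\tilde\alpha}\nu(e)\exp\big(\phi_{t,e}(1)-\phi_t(1)\big)\,dQ\le1.$$
By (2-1) and (5-4),
$$\mathbb E\big(\phi_{t,e}(1)-\phi_t(1)\big)\le_*\tfrac52\Delta\,\mathbb E\#e+C\varepsilon\,\mathbb Ed_u.$$
Together with (5-9) and Lemma 5.4, this shows that the expectation of (5-10) is
$$\le_*3\Delta\,\mathbb E\#e+C\varepsilon\,\mathbb Ed_u+\frac{C\ell}\Delta H(t|x_u)+\frac{Ck}{L^2}.$$
By (5-7), the third term contributes at most $C\ell\varepsilon^9k=C\varepsilon k$ on each level. We sum over the stations and add (5-8), to obtain
$$H(\gamma)\le\mathbb E\sum_Ah_A(\gamma_A)+3\Delta\,\mathbb E\sum_\sigma\#e_\sigma+C\varepsilon\ell k.$$
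In view of (5-5), $X-X'\le C\varepsilon\ell$. This proves Theorem 4.3, and with it Theorem 3.1. ∎

## 6. Questions for further study

The main open question is whether $D_m$ is bounded. A more careful choice of parameters would lower the exponent $24/25$, but the method has a natural limit. The continuation in Section 5.5 requires the number of leaves to be smaller than a power of $n$. It therefore spans $O(\log n)$ halvings, and each use of it loses at least a constant. Balancing the total loss $\log m/\log n$ against the trivial bound $\log n$ suggests that a new idea is needed below $\exp(C\sqrt{\log m})$. This obstacle is absent for very small coefficients, and Proposition 3.3 makes it natural to ask first whether $D_m\le(\log m)^C$.

Analyticity enters through Lemmas 2.1 and 2.2, the growth estimate (2-5), and the contractivity of homogeneous projections. The last property fails if the supremum is taken only over $z_l=\pm1$, that is, over the real characters. It would be interesting to know whether Theorem 3.1 has a counterpart in that setting, where the question is related to the Fourier entropy–influence conjecture [1].
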